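\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Weyl}{\mathbb{A}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\Lag}{\mathsf{L}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\hs}{\mathsf{h}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
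\newcommand{\HH}{\operatorname{HH}}
\newcommand{\md}{\operatorname{-mod}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Finite dimensional representations of quantized resolutions]{Finite dimensional representations of quantized symplectic resolutions with isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count and classify the finite dimensional irreducible representations of quantizations of an arbitrary conical symplectic resolution carrying a Hamiltonian torus action with finitely many fixed points. The span of their characteristic cycles is cut out in the middle homology by explicit linear equations. These equations involve only the period of the quantization and the fixed loci of the elements of finite order in the torus. The main step is to show that the twisted traces of the quantization are governed by equivariant K-theory.
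\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Symplectic resolutions and the counting problem}
Let $X$ be a conical symplectic resolution. So $X$ is a smooth complex symplectic variety, the morphism $\rho:X\rightarrow X_0:=\Spec\C[X]$ is projective and birational, and $\C^\times$ acts on $X$, contracting $X_0$ to a point $0$ and rescaling the symplectic form with a positive weight $d$. We set $\dim X=2n$ and fix an ample class $\theta$.

The filtered quantizations of $\OCat_X$ are indexed by their periods $\lambda\in H^2(X,\C)$. We write $\A^\theta_\lambda$ for the sheaf with period $\lambda$ and $\A_\lambda$ for its algebra of global sections. Central reductions of enveloping algebras and of finite W-algebras, quantized quiver varieties and many truncated shifted Yangians arise in this way. The parameter $\lambda$ is called {\it regular} if the derived global section functor is an equivalence. For such $\lambda$, the Grothendieck group of finite dimensional $\A_\lambda$-modules is identified with that of the category $\A^\theta_\lambda\md_{\rho^{-1}(0)}$ of coherent modules supported on $\rho^{-1}(0)$. All Grothendieck groups below are complexified. Taking characteristic cycles gives a map
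$$\CC: K_0(\A^\theta_\lambda\md_{\rho^{-1}(0)})\rightarrow H_{2n}(\rho^{-1}(0))=H_{2n}(X).$$
The counting problem asks for the image of this map.

For quiver varieties, Bezrukavnikov and Losev \cite{BL} conjectured an answer in terms of Kac-Moody algebras, extending a conjecture of Etingof \cite{E}. Losev proved it for affine quivers and also solved the problem for Gieseker moduli spaces, \cite{Gies,perv}. For general $X$, it is pointed out in \cite[Section 1.5]{BL} that it is not even clear what the conjecture should be. In this paper we solve the problem for every $X$ that has a Hamiltonian torus action with finitely many fixed points.

\subsection{Main results}\label{SS_main}
Let a torus $T$ act on $X$ in a Hamiltonian way, commuting with the contracting action, and assume that $P:=X^T$ is finite. Fix a one-parameter subgroup $\nu:\C^\times\rightarrow T$ whose fixed point set is $P$. For $p\in P$, write the weights of $T_pX$ as $\pm\alpha_{p,1},\ldots,\pm\alpha_{p,n}$, where $\langle\alpha_{p,i},\nu\rangle>0$, and set $\varrho_p:=\frac12\sum_i\alpha_{p,i}$. Lift $\lambda$ to $H^2_T(X)$ and let $\lambda_p\in\tf^*$ be the restriction of the lift to $p$.

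For $V\in K_T(X)$, let $V_p$ be the character of the (derived) fiber at $p$, viewed as a function on $\tf$. For $x=(x_p)\in\C^P$, consider the meromorphic function on $\tf$ given by
\begin{equation}\label{eq:Phi}
\Phi_x(V):=\sum_{p\in P}\frac{x_p\,V_p\,e^{\lambda_p}}{\prod_{i=1}^n(e^{\alpha_{p,i}/2}-e^{-\alpha_{p,i}/2})}.
\end{equation}
Define
$$\Sigma_\lambda:=\{x\in\C^P\mid \Phi_x(V)\text{ is entire for all }V\in K_T(X)\}.$$
This space does not depend on the lift of $\lambda$. It depends only on the class of $\lambda$ modulo $\Pic(X)$, since a line bundle can be absorbed into $V$.

A $T$-stable lagrangian cycle $\Lambda$ in $X$ has a vector of multiplicities $\mm(\Lambda)\in\C^P$. It is defined by the equality $[\Lambda]|_p=\mm_p(\Lambda)\prod_i(-\alpha_{p,i})$ in $H^*_T(p)$, see Subsection \ref{SS_geom}. Finally, the simple objects in the category $\OCat$ for $\A^\theta_\lambda$ are labeled by $P$. We denote them by $L(p)$, and we write $\leqslant$ for the attraction order on $P$. Every simple module supported on $\rho^{-1}(0)$ is one of the $L(p)$.

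\begin{Thm}\label{Thm:main}
The following is true for every $\lambda\in H^2(X,\C)$.
\begin{enumerate}
\item The map $\mm\circ\CC$ is an isomorphism of $K_0(\A^\theta_\lambda\md_{\rho^{-1}(0)})$ onto $\Sigma_\lambda$. In particular, for regular $\lambda$, the algebra $\A_\lambda$ has exactly $\dim\Sigma_\lambda$ finite dimensional irreducible representations.
\item The module $L(p)$ is supported on $\rho^{-1}(0)$ if and only if there is $x\in\Sigma_\lambda$ with $x_p\neq0$ and $x_q=0$ for all $q\not\leqslant p$.
\end{enumerate}
\end{Thm}

The space $\Sigma_\lambda$ has a topological description. Let $r\in\tf_\Q:=\Hom(\C^\times,T)\otimes\Q$, and let $X^r$ be the fixed locus of $\exp(2\pi\sqrt{-1}r)\in T$. Each connected component $Z$ of $X^r$ is symplectic. So a $T$-stable lagrangian cycle in $Z$ has a vector of multiplicities in $\C^{P\cap Z}\subset\C^P$, defined using the weights of $T_pZ$. Let $\Lag_r\subset\C^P$ be the span of these vectors for the lagrangian irreducible components of $Z\cap\rho^{-1}(0)$, where $Z$ runs over all components of $X^r$. For example, $\mm$ identifies $H_{2n}(X)$ with $\Lag_0$. Define a diagonal operator $\phi^\lambda_r$ on $\C^P$ by
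$$(\phi^\lambda_rx)_p:=(-1)^{\sum_i\lfloor\langle\alpha_{p,i},r\rangle\rfloor}\,e^{2\pi\sqrt{-1}\langle\lambda_p,r\rangle}\,x_p.$$

\begin{Thm}\label{Thm:top}
We have $\Sigma_\lambda=\bigcap_{r\in\tf_\Q}(\phi^\lambda_r)^{-1}(\Lag_r)$. Hence a class $\gamma\in H_{2n}(X)$ lies in the image of $\CC$ if and only if $\phi^\lambda_r\mm(\gamma)\in\Lag_r$ for all $r\in\tf_\Q$.
\end{Thm}

The theorems apply to quiver varieties of finite and affine type $A$, to Gieseker spaces, to smooth hypertoric varieties, to resolved slices in affine Grassmannians, and to Slodowy varieties of nilpotent elements that are regular in a Levi subalgebra. They say nothing about resolutions without a torus as above, such as general quiver varieties of types $D$ and $E$. They also do not give the characters of the individual simple modules, only their span.

\subsection{Two consequences}
Partition $P$ into {\it blocks}: the points $p,q$ lie in one block if $(\lambda_p-\varrho_p)-(\lambda_q-\varrho_q)$ is a character of $T$.

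\begin{Cor}\label{Cor:prim}
Assume that all $\alpha_{p,i}$ are primitive in the character lattice of $T$. Then $\Sigma_\lambda=\bigoplus_B(\Lag_0\cap\C^B)$, where $B$ runs over the blocks. In particular, if there is only one block, then $\CC$ is an isomorphism onto $H_{2n}(X)$.
\end{Cor}

The assumption holds, for instance, for the resolved slices in the affine Grassmannian of an adjoint simple group of any type, because there the weights are roots. It cannot be dropped. For the Hilbert scheme of $m>1$ points on $\C^2$ with center of mass $0$, and an integral Cherednik parameter, there is one block and the middle homology is nonzero. Yet there are no finite dimensional representations, \cite{BEG}.

The second consequence generalizes the fact that the number of finite dimensional irreducible representations of a rational Cherednik algebra of type $A$ depends only on the denominator of the parameter.

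\begin{Cor}\label{Cor:Galois}
Assume that $k\lambda\in\Pic(X)$ for some $k\in\Z_{>0}$, and let $a$ be an integer coprime to $k$. Then $\Sigma_{a\lambda}=\Sigma_\lambda$. So the image of $\CC$, and the set of $p$ such that $L(p)$ is supported on $\rho^{-1}(0)$, are the same for $\lambda$ and $a\lambda$.
\end{Cor}

\subsection{Related work}
To our knowledge, the earlier solutions of the counting problem all deal with particular families. Apart from the papers cited above, let us mention \cite{SV} for cyclotomic Cherednik algebras, \cite{LO} for W-algebras, \cite{hyper} for hypertoric varieties and \cite{KTWWY} for simply laced slices. These results rely on structures specific to the family, such as categorical Kac-Moody actions or Kazhdan-Lusztig cells.

Formula (\ref{eq:Phi}) is an analog of the Weyl character formula. It is a classical observation, used for Cherednik algebras in \cite{BEG}, that the character of a finite dimensional module has no poles. This gives the easy inclusion in Theorem \ref{Thm:main}. The issue is the converse: the poles of several infinite dimensional simple modules could cancel. We rule this out by studying twisted traces. They were introduced in this context by Etingof and Stryker \cite{ES} and by Kamnitzer, McBreen and Proudfoot \cite{KMP}; the $D$-module $\Hcal$ of Section \ref{S_traces} is a version of the one in \cite{KMP}. Our tool for computing $\Hcal$ is the categorical cell decomposition of Bellamy, Dodd, McGerty and Nevins \cite{BDMN}, who applied it to compute ordinary Hochschild homology.

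\subsection{Content of the paper}
Section \ref{S_prelim} collects the known results that we need. In Section \ref{S_char} we compute the classes in equivariant K-theory of modules in the category $\OCat$. Section \ref{S_traces} contains the main step, Proposition \ref{Prop:gen}. Theorem \ref{Thm:main} is proved in Section \ref{S_proof}, while Theorem \ref{Thm:top} and the corollaries are proved in Section \ref{S_top}.

\section{Preliminaries}\label{S_prelim}
Nothing in this section is new. We discuss the geometry of the torus action in Subsection \ref{SS_geom}, quantizations and categories $\OCat$ in Subsection \ref{SS_quant}, and the categorical cell decomposition in Subsection \ref{SS_cells}.

\subsection{Cells and lagrangian cycles}\label{SS_geom}
The fiber $\rho^{-1}(0)$ is isotropic and is a deformation retract of $X$, and $H^2(X,\C)$ is spanned by the Chern classes of line bundles, see \cite[Section 2]{BPW}.

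Fix $e\gg0$. Let $\beta$ be the $\C^\times$-action on $X$ for which a function of degree $i$ and $\nu$-weight $j$ has degree $ei+j$. This action is again contracting, and its fixed point set is $P$. So $X$ is paved by the Bialynicki-Birula cells $C_p$, where $C_p$ consists of the points contracted to $p$ by $\beta$. These cells are $T$-stable affine spaces. We number the fixed points $p_1,\ldots,p_N$ in such a way that $X_k:=C_{p_1}\cup\ldots\cup C_{p_k}$ is closed for every $k\geqslant 1$.

The structure sheaves of the closures of the cells generate the equivariant K-theory of $X$, both for $T$ and for $\nu$. Hence every $\nu$-equivariant class lifts to $K_T(X)$. The fixed loci $X^r$ are paved in the same way.

Let $\Lambda$ be a $T$-stable lagrangian cycle. Then $[\Lambda]|_p$ is a scalar multiple of $\prod_i(-\alpha_{p,i})$, \cite[Section 3.4]{MO}, so $\mm(\Lambda)$ is well defined. If $\Lambda$ is compact, then the localization formula reads
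\begin{equation}\label{eq:integral}
\int_\Lambda\omega=\sum_{p\in P}\frac{\mm_p(\Lambda)\,\omega|_p}{\prod_i\alpha_{p,i}},\qquad\omega\in H^*_T(X).
\end{equation}
Set $Y_p:=\{y\in X\mid\lim_{t\rightarrow0}\nu(t)y=p\}$. The attraction order is generated by the relations $q\leqslant p$ for $q\in\overline{Y}_p$. We have $\mm_p(\overline{Y}_p)=1$, and $\mm_q(\overline{Y}_p)=0$ unless $q\leqslant p$.

\subsection{Quantizations and categories $\OCat$}\label{SS_quant}
We use the following facts from \cite{BK,quant,BPW}; they are also summarized in \cite[Section 2]{Gies}.

The sheaves $\A^\theta_\lambda$ are the specializations of a quantization of the universal deformation of $X$, and $(\A^\theta_\lambda)^{opp}\cong\A^\theta_{-\lambda}$. A line bundle $\chi$ quantizes to an $\A^\theta_{\lambda+\chi}$-$\A^\theta_\lambda$-bimodule. Tensoring with it is an equivalence that preserves characteristic cycles. For $k\gg0$, abelian localization holds for $\lambda+k\theta$, that is, the global section functor and the localization functor $\Loc$ are mutually inverse equivalences. In that case the algebra of global sections has finite global dimension, and its finite dimensional modules correspond to the sheaves supported on $\rho^{-1}(0)$.

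All of this is $T$-equivariant, and there is a quantum comoment map $\tf\rightarrow\A_\lambda$, $\xi\mapsto h_\xi$. Set $h:=h_\nu$. We get a grading $\A_\lambda=\bigoplus_j\A^j_\lambda$ by the eigenvalues of $[h,\cdot]$. Replacing the contracting action with $\beta$ changes the filtration on $\A_\lambda$, but it does not change the graded algebra $\A_\lambda$ itself.

The category $\OCat_\nu$ consists of the finitely generated $\A_\lambda$-modules on which $h$ and $\bigoplus_{j>0}\A^j_\lambda$ act locally finitely. It contains all finite dimensional modules. Assume that abelian localization holds. Then we have the following, see \cite[Sections 3, 5, 6]{BLPW}.
\begin{itemize}
\item[(O1)] Every $M\in\OCat_\nu$ has finite length. Its generalized $h$-eigenspaces $M_\mu$ are finite dimensional, and the eigenvalues lie in a finite union of sets $\kappa-\Z_{\geqslant0}$.
\item[(O2)] The simple objects $L(p)$ are labeled by $P$. The characteristic cycle of $\Loc L(p)$ is $[\overline{Y}_p]$ plus a combination of the $[\overline{Y}_q]$ with $q<p$.
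\end{itemize}
The same holds for the category $\OCat_{-\nu}$, where the eigenvalues of $h$ are bounded below. The category $\OCat$ for sheaves, with its labeling, is compatible with tensoring by quantized line bundles.

For $M\in\OCat_\nu$, set $m(M):=\mm(\CC(\Loc M))$. By (O2),
\begin{equation}\label{eq:triang}
m_p(L(p))=1,\qquad m_q(L(p))=0\text{ unless }q\leqslant p.
\end{equation}
So $m:K_0(\OCat_\nu)\rightarrow\C^P$ is an isomorphism.

\subsection{Categorical cell decomposition}\label{SS_cells}
In this subsection we take $\beta$ for the contracting action, so the filtrations and the supports refer to $\beta$.

Let $U_k:=C_{p_k}\cup\ldots\cup C_{p_N}$. This is an open subset of $X$, and $C_{p_k}$ is closed in it. Take an affine neighborhood of $p_k$ in $U_k$ that is stable under $\beta$ and $T$; it contains $C_{p_k}$. On this neighborhood, form the quotient of $\A^\theta_\lambda$ by the left ideal generated by the elements of negative filtration degree. We get a $T$-equivariant module $\Gcal_k$ on $U_k$. Let $\Dcal_k\subset\Dcal:=D^b(\A^\theta_\lambda\md)$ be the full subcategory of complexes supported on $X_k$, and set $\Dcal_0:=0$. The main results of \cite{BDMN}, in the case of isolated fixed points, are as follows.

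\begin{Prop}[\cite{BDMN}]\label{Prop:BDMN}
\begin{enumerate}
\item Restriction to $U_k$ identifies the category of coherent modules on $U_k$ with the quotient of $\A^\theta_\lambda\md$ by the modules supported on $X\setminus U_k$.
\item The associated graded of $\Gcal_k$ is the structure sheaf of $C_{p_k}$, and $\Weyl_k:=\operatorname{End}(\Gcal_k)^{opp}$ is a Weyl algebra.
\item The functor $\RHom(\Gcal_k,\bullet|_{U_k})$ identifies $\Dcal_k/\Dcal_{k-1}$, up to direct summands, with the category of perfect complexes of $\Weyl_k$-modules.
\end{enumerate}
\end{Prop}

We also need Keller's localization theorem, \cite[Theorem 5.2]{K}. It says that Hochschild homology of dg categories is Morita invariant, and that a dg subcategory together with the corresponding dg quotient gives a natural long exact sequence.

\section{Characters}\label{S_char}
The goal of this section is to show that the functions (\ref{eq:Phi}) are the characters of modules in $\OCat_\nu$ twisted by vector bundles. We first put the quantization in a normal form near a fixed point. Then we compute fibers at the fixed points and apply the localization formula. We assume that abelian localization holds for $\lambda$, except in Subsection \ref{SS_normal}, and we write $\A$ for $\A_\lambda$.

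\subsection{Normal form}\label{SS_normal}
Let $\widehat{\A}_p$ be the completion at $p$ of the Rees sheaf of $\A^\theta_\lambda$, with Rees parameter $\hbar$. By the equivariant formal Darboux theorem, $\widehat{\A}_p$ is a completed Weyl algebra. It has generators $x_1,\ldots,x_n,y_1,\ldots,y_n$ with
$$[x_i,x_j]=[y_i,y_j]=0,\qquad[y_i,x_j]=\delta_{ij}\hbar^d.$$
These generators are homogeneous for the contracting action, and $x_i,y_i$ have $T$-weights $-\alpha_{p,i},\alpha_{p,i}$. The element
$$\hbar^dh_\xi+\tfrac12\sum_i\langle\alpha_{p,i},\xi\rangle(x_iy_i+y_ix_i)$$
is central and has degree $d$. So it equals $\hbar^d\langle c_p,\xi\rangle$ for some $c_p\in\tf^*$. The weight $c_p$ does not depend on the choice of generators. Indeed, $c_p-\varrho_p$ gives the image of $h_\xi$ modulo the left ideal generated by the elements of positive $\nu$-weight.

\begin{Lem}\label{Lem:cp}
The difference $c_p-\lambda_p$ does not depend on $p$.
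\end{Lem}
\begin{proof}
Consider $c_p-c_q$ as a function of $\lambda$. Repeat the construction above for the quantization of the universal deformation. The linear functions on $H^2(X,\C)$ have degree $d$ there, so our function is affine.

For the opposite algebra we can use the generators $x_i,-y_i$ and the comoment map $-h_\xi$. This replaces $c_p$ with $-c_p$. So the function is odd, and hence linear.

Finally, let $\chi$ be a $T$-equivariant line bundle, with weights $\chi_p$. Normalize the comoment maps for $\lambda+\chi$ and $\lambda$ so that $b\mapsto h_\xi b-bh_\xi$ is the differential of the $T$-action on the bimodule quantizing $\chi$. The completion of this bimodule at $p$ is freely generated, on either side, by a homogeneous element of weight $\chi_p$. This element identifies the two completed algebras and shows that $c_p(\lambda+\chi)=c_p(\lambda)+\chi_p$. Since line bundles span $H^2(X,\C)$, the lemma follows.
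\end{proof}

We add constants to the $h_\xi$ to achieve $c_p=\lambda_p$ for all $p$. Then
\begin{equation}\label{eq:h}
\hbar^dh_\xi=-\sum_i\langle\alpha_{p,i},\xi\rangle x_iy_i+\hbar^d\langle\lambda_p-\varrho_p,\xi\rangle.
\end{equation}

\subsection{Fibers at the fixed points}
The action of $\tf$ on a module in $\OCat_\nu$ is locally finite. So the module is a direct sum of submodules whose generalized $\tf$-weights are congruent modulo the characters of $T$. Let $M$ be such a summand, and let $\kappa\in\tf^*$ represent its weights. We make $M$ equivariant by letting $T$ act by the character $\chi$ on the generalized weight space of weight $\kappa+\chi$. Choose a $T$-stable good filtration on $\Loc M$, and let $\Fcal$ be the associated graded sheaf.

\begin{Prop}\label{Prop:fiber}
We have $m_p(M)=0$ unless $\lambda_p-\varrho_p-\kappa$ is a character of $T$, and
$$\Fcal_p=m_p(M)\,e^{\lambda_p-\varrho_p-\kappa}\prod_i(1-e^{\alpha_{p,i}}).$$
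\end{Prop}
\begin{proof}
We drop the index $p$ from $\alpha_{p,i}$. Let $\widehat{M}$ be the completion at $p$ of the Rees module of $\Loc M$. Let $K=\widehat{M}\otimes\bigwedge(e_1,\ldots,e_n)$ be the Koszul complex of the commuting operators $x_1,\ldots,x_n$, where $e_i$ has weight $-\alpha_i$. For a character $\chi$, let $K^\chi$ be the component of weight $\chi$. It is a complex of complete flat $\C[[\hbar]]$-modules.

{\it Step 1}. The completion of $\Fcal$ at $p$ has a finite equivariant free resolution over $\C[[x,y]]$. Therefore $K/\hbar K$ is quasi-isomorphic to a finite complex of free $\C[[y]]$-modules whose generators have virtual character $\Fcal_p$. All $y_i$ have positive $\nu$-weight. So the homology of $K^\chi/\hbar K^\chi$ is finite dimensional, and its Euler characteristic is the coefficient of $e^\chi$ in the expansion of $\Fcal_p\prod_i(1-e^{\alpha_i})^{-1}$. It follows that $K^\chi$ is a perfect complex over $\C[[\hbar]]$, and that $K^\chi[\hbar^{-1}]$ has the same Euler characteristic.

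{\it Step 2}. The anticommutator of the differential with $y_i\otimes(e_i\wedge\cdot)$ is $x_iy_i+\hbar^dn_i$, where $n_i$ is the degree in $e_i$. By (\ref{eq:h}), the operator
$$\hbar^d\Big(h_\xi-\sum_i\langle\alpha_i,\xi\rangle n_i-\langle\lambda_p-\varrho_p,\xi\rangle\Big)$$
is null-homotopic. On $K^\chi$ it is the sum of the scalar $\hbar^d\langle\kappa+\chi-\lambda_p+\varrho_p,\xi\rangle$ and a nilpotent operator. So $K^\chi[\hbar^{-1}]$ is acyclic unless $\chi=\lambda_p-\varrho_p-\kappa$.

{\it Step 3}. By Steps 1 and 2, we have $\Fcal_p=c\,e^{\lambda_p-\varrho_p-\kappa}\prod_i(1-e^{\alpha_i})$ for an integer $c$, and $c=0$ if the exponent is not a character. The term of degree $n$ in the equivariant Chern character of $\Fcal$ is the class of its support cycle. Comparing the terms of degree $n$ at $p$, we get $c=m_p(M)$.
\end{proof}

\subsection{Euler characteristics}
Let $M$ be as above, and let $G$ be a finitely generated graded $\A$-module, not necessarily in $\OCat_\nu$. We grade $M$ by the action of $\nu$. Then the spaces $\Ext^i_\A(G,M)$ are graded, with finite dimensional components. Set
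$$\ch(G,M):=\sum_{i,j}(-1)^i\dim\Ext^i_\A(G,M)^j\,z^{\langle\kappa,\nu\rangle+j}.$$
This series does not depend on the representative $\kappa$. We extend it linearly to all $M\in K_0(\OCat_\nu)$.

\begin{Prop}\label{Prop:char}
The following is true.
\begin{enumerate}
\item If $M$ is finite dimensional, then $m(M)\in\Sigma_\lambda$.
\item For every $G$ there is $V\in K_T(X)$ such that, for all $M\in K_0(\OCat_\nu)$, the series $\ch(G,M)$ is the expansion at $z=\infty$ of $\Phi_{m(M)}(V)$ evaluated at $\nu\log z$.
\end{enumerate}
\end{Prop}
\begin{proof}
We may assume that $M$ is as in Proposition \ref{Prop:fiber}. That proposition gives
\begin{equation}\label{eq:Lef}
e^{\kappa}\sum_{p\in P}\frac{V_p\Fcal_p}{\prod_i(1-e^{\alpha_{p,i}})(1-e^{-\alpha_{p,i}})}=\Phi_{m(M)}(V).
\end{equation}
If $M$ is finite dimensional, then $\Fcal$ has compact support. By the localization theorem in K-theory, \cite{T}, the sum in (\ref{eq:Lef}) is then the character of the finite dimensional virtual representation $R\Gamma(X,V\otimes\Fcal)$. This proves (1).

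Let us prove (2). The sheaf $\Fcal$ is supported on the preimage of the attracting locus $Y_0\subset X_0$ of $\nu$. The algebra $\C[Y_0]$ is nonpositively graded by $\nu$, and its component of degree $0$ is $\C$. So $R\Gamma(X,V\otimes\Fcal)$ has finite dimensional $\nu$-weight spaces, with weights bounded above. By the localization theorem again, its character is the expansion at $z=\infty$ of the sum in (\ref{eq:Lef}).

Choose a $\nu$-stable good filtration on $\Loc G$, and let $V\in K_T(X)$ lift the dual of the class $[\gr\Loc G]$.By abelian localization, we can compute $\Ext_\A(G,M)$ on $X$. It is then the cohomology of a complete filtered complex whose associated graded computes $\Ext_{\OCat_X}(\gr\Loc G,\Fcal)$. In each weight the latter is finite dimensional, so the two Euler characteristics agree.
\end{proof}

\section{Twisted traces}\label{S_traces}
The series $\ch(G,M)$ only record dimensions of weight spaces. To tell simple modules apart we need the traces of all elements of $\A^0$. In this section we show that the former determine the latter by means of differential operators in $z$. We introduce the relevant $D$-module in Subsection \ref{SS_H}, compute it for Weyl algebras in Subsection \ref{SS_Weyl}, and treat the general case in Subsection \ref{SS_gen}.

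\subsection{The module $\Hcal$}\label{SS_H}
Let $A=\bigoplus_jA^j$ be an algebra graded by the eigenvalues of $[h,\cdot]$, where $h\in A$. Set
$$\Hcal(A):=A^0[z^{\pm1}]\big/\operatorname{Span}_{\C[z^{\pm1}]}\{ab-z^jba\mid j\in\Z,\ a\in A^j,\ b\in A^{-j}\}.$$
Let $\Ds$ be the algebra of differential operators on $\C^\times$, generated by $z^{\pm1}$ and $\hs=z\partial_z$. The formula $\hs(az^k):=(h+k)az^k$ makes $\Hcal(A)$ into a $\Ds$-module.

This module has a categorical meaning. Let $A\langle k\rangle$ be the free graded module with generator in degree $k$. Send the endomorphism of $A\langle k\rangle$ given by $a\in A^0$ to $az^{-k}$. This identifies $\Hcal(A)$ with $\HH_0$ of the category of perfect complexes of graded $A$-modules. The element $z$ acts by a shift of grading. The element $\hs$ acts by the endomorphism $\eta$ of the identity functor that equals $h-j$ on the component of degree $j$ of a module. In particular, a perfect graded complex $G$ has a class $[G]\in\Hcal(A)$, the class of its identity endomorphism.

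Let $M$ be an $A$-module that is the sum of finite dimensional generalized $h$-eigenspaces $M_\mu$. Set
$$f_M(az^k):=\sum_{\mu\in\C}\tr(a|M_\mu)\,z^{\mu+k}.$$
For $a\in A^j$ and $b\in A^{-j}$ we have $\tr(ab|M_\mu)=\tr(ba|M_{\mu-j})$. Also $\tr(ha|M_\mu)=\mu\tr(a|M_\mu)$ for $a\in A^0$. So $f_M$ is a $\Ds$-linear map from $\Hcal(A)$ to the space of formal sums of complex powers of $z$. It is additive in $M$. For $A=\A$ and $M\in\OCat_\nu$, we have
\begin{equation}\label{eq:fG}
f_M([G])=\ch(G,M).
\end{equation}
Indeed, for projective $G$ both sides compute the trace of an idempotent on $\Hom(F,M)$, where $F$ is a free graded module. The general case follows by taking a finite projective resolution.

\subsection{Weyl algebras}\label{SS_Weyl}
Let $\Weyl$ be the Weyl algebra with generators $u_i,v_i$ for $i=1,\ldots,l$, where $[v_i,u_i]=1$; we allow $l=0$. Set $t_i:=u_iv_i$. Take $h=c-\sum_ia_it_i$, where $c\in\C$ and the $a_i$ are positive integers. Set $w_i:=z^{-a_i}$ and $\Delta:=\prod_i(1-w_i)$.

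\begin{Lem}\label{Lem:Weyl}
The $\Ds$-module $\Hcal(\Weyl)$ is isomorphic to $z^c\C[z^{\pm1},\Delta^{-1}]$, and it is generated by the class $[\Weyl]$.
\end{Lem}
\begin{proof}
A monomial in $\Weyl^0$ that does not commute with some $t_i$ is a multiple of its commutator with $t_i$. So it vanishes in $\Hcal(\Weyl)$. Hence $\Hcal(\Weyl)$ is spanned over $\C[z^{\pm1}]$ by $\C[t_1,\ldots,t_l]$.

Apply the defining relation to $a=u_i$ and $b=v_ig(t)$. We see that every polynomial $F$ divisible by $t_i$ satisfies
$$F(t_1,\ldots,t_l)=w_iF(t_1,\ldots,t_i+1,\ldots,t_l)$$
in $\Hcal(\Weyl)$. In terms of the binomial basis, this says that $(1-w_i)\binom{t_i}{s+1}=w_i\binom{t_i}{s}$ for $s\geqslant0$, also after multiplication by any polynomial in the other variables. For a fixed $i$, the $\C[z^{\pm1}]$-module with generators $\binom{t_i}{s}$ and these relations is $\C[z^{\pm1},(1-w_i)^{-1}]$, where $\binom{t_i}{s}$ corresponds to $w_i^s(1-w_i)^{-s-1}$. Taking the tensor product over $i$, we get a surjection $\C[z^{\pm1},\Delta^{-1}]\twoheadrightarrow\Hcal(\Weyl)$.

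Now take $M=\C[u_1,\ldots,u_l]$. Since $\sum_j\binom{j}{s}w^j=w^s(1-w)^{-s-1}$, the composition of our surjection with $f_M$ is multiplication by $z^c$ followed by expansion at $z=\infty$. This map is injective. So $f_M$ identifies $\Hcal(\Weyl)$ with $z^c\C[z^{\pm1},\Delta^{-1}]$, and it sends $[\Weyl]$ to $z^c\Delta^{-1}$.

The submodule generated by $z^c\Delta^{-1}$ contains $z^c\C[z^{\pm1}]$. The quotient by $z^c\C[z^{\pm1}]$ is the direct sum of the delta modules at the zeroes of $\Delta$. These are simple and pairwise non-isomorphic, and $z^c\Delta^{-1}$ has a nonzero component in each of them. So $z^c\Delta^{-1}$ is a generator.
\end{proof}

\subsection{Generation by classes of modules}\label{SS_gen}
We write $\Hcal$ for $\Hcal(\A)$.

\begin{Prop}\label{Prop:gen}
Assume that abelian localization holds for $\lambda$ and the contracting action $\beta$. Then there are finitely generated graded $\A$-modules $G_1,\ldots,G_N$ and $\Ds$-submodules
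$$0=\Hcal_0\subset\Hcal_1\subset\ldots\subset\Hcal_N=\Hcal$$
with the following properties.
\begin{enumerate}
\item $\Hcal_k=\Hcal_{k-1}+\Ds[G_k]$. In particular, the classes $[G_1],\ldots,[G_N]$ generate $\Hcal$.
\item $\Hcal_k/\Hcal_{k-1}$ is a quotient of $z^{c_k}\C[z^{\pm1},\Delta_k^{-1}]$ for some $c_k\in\C$ and some nonzero $\Delta_k\in\C[z^{\pm1}]$.
\end{enumerate}
\end{Prop}
\begin{proof}
We use the notation of Subsection \ref{SS_cells}, and we identify $\A^\theta_\lambda\md$ with $\A\md$. The proof is in several steps.

{\it Step 1}. Let us describe the grading on $\Weyl_k$. The filtration on $\Gcal_k$ is bounded below. So we can compute its space of sections from the completion at $p_k$, using the generators from Subsection \ref{SS_normal} for the action $\beta$. None of these generators has $\beta$-degree $0$, and the degrees of $x_i$ and $y_i$ have a positive sum. The space of sections of $\Gcal_k$ is the quotient of the Weyl algebra by the left ideal generated by the generators of negative degree. The endomorphisms of this module correspond to the vectors killed by those generators. Hence $\Weyl_k$ is generated by the pairs $x_i,y_i$ in which both elements have positive degree. The $\nu$-weights of these elements are $\mp\langle\alpha_{p_k,i},\nu\rangle\neq0$. So the graded algebra $\Weyl_k$ has the form considered in Subsection \ref{SS_Weyl}.

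{\it Step 2}. We claim that there is a finitely generated graded $\A$-module $G_k$ whose restriction to $U_k$ is $\Gcal_k$, compatibly with the action of $\nu$. The $\A$-module $E:=\Gamma(U_k,\Gcal_k)$ is graded, being a union of finite dimensional $T$-stable filtration terms. For a finitely generated module $M$ we have $\Hom_\A(M,E)=\Hom(M|_{U_k},\Gcal_k)$.

If $M\subset E$, then $M|_{U_k}\rightarrow\Gcal_k$ is injective. Indeed, by (1) of Proposition \ref{Prop:BDMN}, the kernel is the restriction of a submodule of $M$, and this submodule maps to zero in $E$. By the same result, $\Gcal_k$ is the restriction of some finitely generated module. So $M|_{U_k}\rightarrow\Gcal_k$ is surjective for all large enough $M\subset E$. We take for $G_k$ a large enough finitely generated graded submodule of $E$.

By (3) of Proposition \ref{Prop:BDMN} and induction on $k$, the modules $G_1,\ldots,G_k$ generate $\Dcal_k$ as a thick subcategory.

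{\it Step 3}. Let $\Ecal$ be the dg category of perfect complexes of graded $\A$-modules. Let $\Ecal_k\subset\Ecal$ be the thick subcategory generated by the grading shifts of $G_1,\ldots,G_k$. A complex of graded modules that is right orthogonal to all shifts of $G_1,\ldots,G_N$ is right orthogonal to $\Dcal_N=\Dcal$, so it is acyclic. Thus these shifts are compact generators of the graded derived category, and $\Ecal_N=\Ecal$ by \cite{N}.

Set $G':=\bigoplus_{i<k}G_i$. The endomorphism complex of $G_k$ in $\Dcal_k/\Dcal_{k-1}$ is the cone of
$$\RHom(G',G_k)\otimes^L_{\RHom(G',G')}\RHom(G_k,G')\rightarrow\RHom(G_k,G_k).$$
This cone is graded. Its component of degree $j$ is the complex of morphisms from $G_k\langle j\rangle$ to $G_k$ in $\Ecal_k/\Ecal_{k-1}$. By Proposition \ref{Prop:BDMN}, the cohomology of the cone is $\Weyl_k^{opp}$, placed in cohomological degree $0$. The grading on it is that of Step 1, because restriction to $U_k$ is equivariant. Therefore $\Ecal_k/\Ecal_{k-1}$ is Morita equivalent to the category of perfect complexes of graded $\Weyl_k$-modules, and $G_k$ goes to $\Weyl_k$.

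The endomorphism $\eta$ of the identity functor descends to the quotient. Its value on $G_k$ is an element $h'\in\Weyl_k^0$, and naturality of $\eta$ says that $[h',a]=ja$ for $a\in\Weyl_k^j$. Since the center of $\Weyl_k$ is $\C$, the element $h'$ has the form considered in Subsection \ref{SS_Weyl}. So $\HH_0(\Ecal_k/\Ecal_{k-1})=\Hcal(\Weyl_k)$ as a $\Ds$-module.

{\it Step 4}. Keller's theorem gives an exact sequence
$$\HH_0(\Ecal_{k-1})\rightarrow\HH_0(\Ecal_k)\rightarrow\Hcal(\Weyl_k).$$
It is $\Ds$-linear, because the functors involved commute with the grading shift and with $\eta$. The second map sends $[G_k]$ to $[\Weyl_k]$, which is a generator by Lemma \ref{Lem:Weyl}. So the cokernel of the first map is isomorphic to $\Hcal(\Weyl_k)$ and is generated by $[G_k]$. It remains to take for $\Hcal_k$ the image of $\HH_0(\Ecal_k)$ in $\HH_0(\Ecal)=\Hcal$.
\end{proof}

\section{Proof of Theorem \ref{Thm:main}}\label{S_proof}
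We start with a solution of our equations and form the corresponding virtual module in $\OCat_\nu$. Proposition \ref{Prop:gen} will show that all its twisted traces are finite sums. We then compare it with a virtual module in $\OCat_{-\nu}$ to see that its constituents are finite dimensional.

{\it Step 1}. Nothing in the theorem changes when we add a multiple of $\theta$ to $\lambda$, apart from the statement about regular parameters, which follows from the rest of (1). So we may assume that abelian localization holds both for the original contracting action and for $\beta$. By (\ref{eq:triang}) and Proposition \ref{Prop:char}, the map $m$ embeds $K_0$ of the category of finite dimensional modules into $\Sigma_\lambda$.

Conversely, take $x\in\Sigma_\lambda$ and write $x=m(M)$, where $M=\sum_pb_p[L(p)]$ and $b_p\in\C$. We need to show that $L(p)$ is finite dimensional whenever $b_p\neq0$.

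{\it Step 2}. We claim that $f_M(u)$ is a finite sum of powers of $z$ for every $u\in\Hcal$. For $V\in K_T(X)$, the value of $\Phi_x(V)$ at $t\nu$ has the form
$$\sum_\kappa e^{\kappa t}R_\kappa(e^t).$$
Here the $R_\kappa$ are rational functions, and $\kappa$ runs over finitely many numbers that are distinct modulo $\Z$. The translation $t\mapsto t+2\pi\sqrt{-1}$ multiplies the summands by pairwise different scalars. So each summand is a linear combination of translates of the sum, and hence is entire. Therefore each $R_\kappa$ is a Laurent polynomial.

By (\ref{eq:fG}) and Proposition \ref{Prop:char}, it follows that $f_M([G])$ is a finite sum for every finitely generated graded module $G$. The finite sums form a $\Ds$-module, and $f_M$ is $\Ds$-linear. So the claim follows from (1) of Proposition \ref{Prop:gen}.

{\it Step 3}. Let $L_1,\ldots,L_s$ be pairwise non-isomorphic simple modules in $\OCat_\nu$, or in $\OCat_{-\nu}$, and let $\mu\in\C$. We claim that the nonzero functionals among $\tr(\cdot|(L_i)_\mu)$ on $\A^0$ are linearly independent.

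If $(L_i)_\mu\neq0$, then it is a simple $\A^0$-module, because each of its nonzero vectors generates $L_i$. Moreover, $L_i$ is the quotient of $\A\otimes_{\A^0}(L_i)_\mu$ by the largest submodule that has no component of weight $\mu$. So the nonzero spaces $(L_i)_\mu$ are pairwise non-isomorphic finite dimensional simple $\A^0$-modules. The claim follows from the density theorem.

{\it Step 4}. Let $\mathbb{F}$ be the $\Ds$-module of formal sums $\sum_\mu a_\mu z^\mu$ whose exponents lie in a finite union of sets $\kappa+\Z_{\geqslant0}$. It has no $\C[z^{\pm1}]$-torsion. So a $\Ds$-linear map $z^c\C[z^{\pm1},\Delta^{-1}]\rightarrow\mathbb{F}$ is determined by the image of $z^c$. This image is an eigenvector for $\hs$ with eigenvalue $c$, hence a multiple of $z^c$. By (2) of Proposition \ref{Prop:gen}, we get
$$\dim\Hom_{\Ds}(\Hcal,\mathbb{F})\leqslant N.$$
The category $\OCat_{-\nu}$ has $N$ simple objects $L'$. The maps $f_{L'}$ take values in $\mathbb{F}$, and they are linearly independent by Step 3. So they form a basis of $\Hom_{\Ds}(\Hcal,\mathbb{F})$.

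{\it Step 5}. By Step 2, $f_M$ takes values in $\mathbb{F}$. By Step 4, $f_M=f_{M'}$ for some $M'\in K_0(\OCat_{-\nu})$. The weights of the simples in $\OCat_{-\nu}$ are bounded below. So there is a real number $\mu_0$ such that
$$\sum_pb_p\tr(a|L(p)_\mu)=0\quad\text{for all }a\in\A^0\text{ and all }\mu\text{ with }\operatorname{Re}\mu<\mu_0.$$
By Step 3, if $b_p\neq0$, then $L(p)_\mu=0$ for all such $\mu$. Together with (O1), this shows that $L(p)$ is finite dimensional. Part (1) of the theorem is proved.

{\it Step 6}. Let us prove (2). If $L(p)$ is finite dimensional, then $x=m(L(p))$ has the required properties, by (\ref{eq:triang}).

Conversely, let $x$ be as in (2), and write $x=\sum_qb_qm(L(q))$. If $q$ is maximal among the points with $b_q\neq0$, then $x_q=b_q\neq 0$ by (\ref{eq:triang}), so $q\leqslant p$. Hence $b_q=0$ for all $q\not\leqslant p$, and so $b_p=x_p\neq0$. By Step 5, $L(p)$ is finite dimensional. \qed

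\section{Fixed loci}\label{S_top}
Here we prove Theorem \ref{Thm:top} by expanding the functions (\ref{eq:Phi}) near their possible poles. Then we deduce Corollaries \ref{Cor:prim} and \ref{Cor:Galois}.

\subsection{Proof of Theorem \ref{Thm:top}}
The poles of $\Phi_x(V)$ lie on the hyperplanes
\begin{equation}\label{eq:hyp}
\{\xi\in\tf\mid\langle\alpha_{p,i},\xi\rangle=2\pi\sqrt{-1}\,k\},\qquad k\in\Z.
\end{equation}
Each of them meets $2\pi\sqrt{-1}\,\tf_\Q$. A function that has a pole along a hyperplane is not holomorphic at any point of it. So Theorem \ref{Thm:top} follows from Theorem \ref{Thm:main} and the next proposition.

\begin{Prop}\label{Prop:local}
Let $r\in\tf_\Q$ and $x\in\C^P$. The functions $\Phi_x(V)$, $V\in K_T(X)$, are all holomorphic at $\xi_0:=2\pi\sqrt{-1}\,r$ if and only if $\phi^\lambda_rx\in\Lag_r$.
\end{Prop}
\begin{proof}
Set $g:=\exp(\xi_0)$ and $y:=\phi^\lambda_rx$. We expand functions on $\tf$ in $s=\xi-\xi_0$, and we write $\widehat{H}^*_T$ for equivariant cohomology completed with respect to the degree.

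{\it Step 1}. For an equivariant vector bundle $V$, decompose its restriction to $X^r$ into the eigenbundles $V_\zeta$ of $g$. Set $\ch^g(V):=\sum_\zeta\zeta\ch_T(V_\zeta)\in\widehat{H}^*_T(X^r)$. Then $V_p(\xi_0+s)=\ch^g(V)|_p$.

The image of $\ch^g$ is dense. Indeed, the restriction $K_T(X)\rightarrow K_T(X^r)$ becomes an isomorphism after localization at $g$, by \cite{T}. Since $X^r$ is paved by $T$-stable affine spaces, $\ch^g$ identifies the completion of $K_T(X^r)$ at $g$ with $\widehat{H}^*_T(X^r)$.

{\it Step 2}. Let $Z$ be a component of $X^r$, of dimension $2n_Z$, and let $p\in P\cap Z$. Let $D_p$ be the denominator of the term of $p$ in (\ref{eq:Phi}). Let $e_p$ be the product of the $\alpha_{p,i}$ with $\langle\alpha_{p,i},r\rangle\in\Z$, and set $\epsilon_p:=(-1)^{\sum_i\lfloor\langle\alpha_{p,i},r\rangle\rfloor}$. We claim that there is an invertible element $w\in\widehat{H}^*_T(Z)$ such that
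\begin{equation}\label{eq:denom}
D_p(\xi_0+s)=\epsilon_p\,e_p(s)\,w|_p\quad\text{for all }p\in P\cap Z.
\end{equation}

The function $(-1)^nD_p^2$ is the fiber at $p$ of $\sum_j(-1)^j\bigwedge^jT^*X$. On $Z$, the image of this class under $\ch^g$ is the product of the Euler class of $TZ$ and an invertible element $u$. The Euler class restricts to $(-1)^{n_Z}e_p^2$. Hence $(D_p/e_p)^2=(-1)^{n-n_Z}u|_p$.

The sign of $\sin(\pi a)$ is $(-1)^{\lfloor a\rfloor}$ for $a\notin\Z$, and $\cos(\pi a)=(-1)^a$ for $a\in\Z$. So the value of $\epsilon_pD_p/e_p$ at $s=0$ is
$$\prod_{\langle\alpha_{p,i},r\rangle\notin\Z}2\sqrt{-1}\,\big|\sin\pi\langle\alpha_{p,i},r\rangle\big|.$$
This number depends only on the eigenvalues of $g$ on $T_pX$, so it is the same for all $p\in P\cap Z$. We take for $w$ the square root of $(-1)^{n-n_Z}u$ that has this constant term. This proves (\ref{eq:denom}).

{\it Step 3}. Let $\tilde\lambda\in H^2_T(X)$ be the chosen lift of $\lambda$. By Steps 1 and 2,
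$$\Phi_x(V)(\xi_0+s)=\sum_Z\sum_{p\in P\cap Z}\frac{y_p}{e_p}\big(\ch^g(V)\,e^{\tilde\lambda}\,w^{-1}\big)\big|_p.$$
Ideals in $\C[[s]]$ are closed, and $e^{\tilde\lambda}w^{-1}$ is invertible. By the density established in Step 1, all these functions are holomorphic at $s=0$ if and only if the following holds for every $Z$: the functional
$$I_Z:\omega\mapsto\sum_{p\in P\cap Z}\frac{y_p\,\omega|_p}{e_p}$$
maps $H^*_T(Z)$ to $\C[\tf]$.

{\it Step 4}. The variety $Z$ retracts onto the compact isotropic subvariety $Z_0:=Z\cap\rho^{-1}(0)$, and it has no odd cohomology. So $H^*_T(Z)$ is a free $\C[\tf]$-module, and its dual is the equivariant homology $H^T_*(Z_0)$. The functional $I_Z$ lowers the degree by $2n_Z$. Hence it takes values in $\C[\tf]$ if and only if it is given by a class in $H^T_{2n_Z}(Z_0)$. Since $\dim Z_0\leqslant n_Z$, the classes of the lagrangian components of $Z_0$ form a basis of this space. By (\ref{eq:integral}), applied to $Z$, the functional $I_Z$ is the integral over a combination $\Lambda$ of these components if and only if $(y_p)_{p\in P\cap Z}=\mm(\Lambda)$. So the condition of Step 3 is equivalent to $y\in\Lag_r$.
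\end{proof}

\subsection{Proof of Corollary \ref{Cor:prim}}
If all $\alpha_{p,i}$ are primitive, then each hyperplane (\ref{eq:hyp}) contains a point $2\pi\sqrt{-1}\,r$ with $r\in\Hom(\C^\times,T)$. So it is enough to impose the conditions of Proposition \ref{Prop:local} for these $r$. For them, $X^r=X$ and $\Lag_r=\Lag_0$, while $\phi^\lambda_r$ multiplies $x_p$ by $e^{2\pi\sqrt{-1}\langle\lambda_p-\varrho_p,r\rangle}$. These operators give a representation of the lattice $\Hom(\C^\times,T)$ on $\C^P$ whose isotypic components are the subspaces $\C^B$. So they span the same space as the projections to the $\C^B$. Hence $x\in\Sigma_\lambda$ if and only if all these projections of $x$ lie in $\Lag_0$. \qed

\begin{Rem}
For the minimal resolution of the singularity $A_{\ell-1}$, the torus $T=\C^\times$ has $\ell$ fixed points, each with weights $\pm1$. The vector $\mm$ of an exceptional curve is the difference of two coordinate vectors, so $\Lag_0=\{x\mid\sum_px_p=0\}$. The corollary says that, for regular $\lambda$, the number of finite dimensional irreducible representations is $\ell$ minus the number of blocks. This is the rank of the integral root system, in agreement with \cite{BL}.
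\end{Rem}

\subsection{Proof of Corollary \ref{Cor:Galois}}
By Theorem \ref{Thm:main}, the space $\Sigma_\lambda$ does not change if we replace $T$ with $\C^\times$ acting through $\nu$. So we may assume that the $\alpha_{p,i}$ are positive integers. Let $b$ be their least common multiple. If $r\notin\frac1b\Z$, then $X^r=P$ and $\Lag_r=\C^P$. So only $r\in\frac1b\Z$ matter in Theorem \ref{Thm:top}.

Since $\Sigma_{a\lambda}$ depends only on $a$ modulo $k$, we may assume that $a$ is coprime to $2b$. For $r\in\frac1b\Z$ we then have $X^{ar}=X^r$, and hence $\Lag_{ar}=\Lag_r$. Further, $\phi^{a\lambda}_r=\delta\,\phi^\lambda_{ar}$, where $\delta$ is the diagonal operator with entries
$$\delta_p=\prod_i\sigma(r\alpha_{p,i}),\qquad\sigma(s):=(-1)^{\lfloor as\rfloor-\lfloor s\rfloor}.$$
On $\frac1b\Z$, the function $\sigma$ is even and has period $1$. So $\delta_p$ depends only on the eigenvalues of $\exp(2\pi\sqrt{-1}r)$ on $T_pX$. Therefore it is constant on each component of $X^r$, and $\delta$ preserves $\Lag_r$.

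Now let $x\in\Sigma_\lambda$. Then $\phi^\lambda_{ar}x\in\Lag_{ar}=\Lag_r$, and so $\phi^{a\lambda}_rx\in\Lag_r$. Thus $\Sigma_\lambda\subset\Sigma_{a\lambda}$. The opposite inclusion follows by applying this to $a\lambda$ and an inverse of $a$ modulo $k$. The remaining claims follow from Theorem \ref{Thm:main}. \qed

\end{document}
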